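\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wind}{wind}

\title{$T$-invariants separate all global knots in $T^2\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Fiedler conjectured that his $T$-invariants separate global knots in $F^2\times\R$, and proved it for $\Z/2\Z$-pure knots in the thickened torus. We prove that $T$-invariants of finite type separate all global knots in the thickened torus, and that the conjecture fails for every closed surface of higher genus.

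It follows from the proof that conjugation invariants of finite type separate the conjugacy classes of every braid group. The main step reconstructs a pseudo-Anosov map of the sphere from the linking numbers of its periodic points.
\end{abstract}

\section{Introduction and main results}

Fix a closed oriented surface $F^2$ and a \emph{non-elliptic} vector field $v$ on it: the zeros of $v$ are non-degenerate saddles, and there are no limit cycles. Following Fiedler \cite{F}, a knot $K$ in $F^2\times\R$ is \emph{global} if its projection is transversal to $v$. Such a knot is canonically oriented. Smoothing a crossing $q$ splits it into two loops $K_q^\pm$. For a quotient $G$ of $H_1(F^2;\Z)$, the chord of $q$ in the Gauss diagram carries the writhe $w(q)$ and the \emph{marking} $[K_q^+]_G$. The knot is \emph{$G$-pure} if no marking equals $0$ or $\pm[K]_G$.

Fiedler attached to $G$-pure knots a family of invariants, the $T$-invariants. He conjectured \cite[sect.~3]{F} that they separate all global knots other than \emph{solid torus knots}, which are those that can be moved to lie over an annulus. We decide this conjecture in each genus. Only two features of the definition \cite[Def.~3.3 and 3.4]{F} are needed.
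\begin{itemize}
\item[(T1)] The $T$-invariant of degree $0$ is the regular homotopy class of the projection. Every other $T$-invariant is a function of the Gauss diagram with its writhes and its markings in $H_1(F^2;\Z)$.
\item[(T2)] A \emph{Gauss diagram formula} counts the subdiagrams of a given marked shape, with an integer weight depending on their writhes. A finite sum of such formulas which avoids the markings $0,\pm[K]_G$ and is invariant under isotopy through global knots is a $T$-invariant of finite type, written $T_K(\emptyset;c(\emptyset))$.
\end{itemize}
As in \cite[sect.~2]{F}, the field $v$ is fixed. Invariance in (T2) refers to knots transversal to $v$ in a given homology class.

\subsection{The torus}

On $T^2$ we use the field of \cite[sect.~4]{F}, tangent to the fibers of a projection $T^2\to S^1$. A global knot covers $S^1$ with some degree $n$. Let $G=\Z/n\Z$ be the quotient of $H_1(T^2;\Z)$ by $[K]$ and the class of a fiber. The markings lie in $\{1,\dots,n-1\}$, so $K$ is always $G$-pure.

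\begin{theor}\label{torus}
Two global knots in $T^2\times\R$ are isotopic if and only if they have the same homology class and the same finite type $T$-invariants $T_K(\emptyset;c(\emptyset))$ for $G=\Z/n\Z$.
\end{theor}

The separation theorem of \cite{F} assumes that the knots are $\Z/2\Z$-pure and have primitive homology class. Their diagrams admit no third Reidemeister move, and this rigidity is now part of Manturov's theory of parity \cite{M}. Theorem~\ref{torus} has neither hypothesis, and it includes the solid torus knots. Unlike \cite{F}, we obtain no explicit bound on the degree of a separating invariant.

\subsection{Higher genus}

\begin{theor}\label{genus}
Every closed oriented surface of genus at least $2$ carries a non-elliptic field with two non-isotopic global knots on which all $T$-invariants agree. The knots are $G$-pure for a quotient $G\cong\Z/2\Z$, and they are not solid torus knots.
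\end{theor}

The sphere has no non-elliptic field. So the torus is the only closed surface on which $T$-invariants separate.

\subsection{Closed braids}

Let $B_n$ and $P_n$ be the braid group and the pure braid group.

\begin{theor}\label{braids}
Two non-conjugate elements of $B_n$ are distinguished by an integer-valued Vassiliev invariant of braids which is constant on conjugacy classes. For every prime $p$, two non-conjugate elements of $P_n$ remain non-conjugate in some finite $p$-group quotient.
\end{theor}

Vassiliev invariants were known to separate \emph{elements} of braid groups, by work of Bar-Natan and Kohno (see \cite{BN}), extended to surfaces in \cite{GM-P}. For further invariants of closed braids see \cite{F2}. The closest results on conjugacy that we know are profinite. Liu \cite{Li} proved that the actions of a mapping class on finite quotients determine it up to finitely many conjugacy classes, and Xu \cite{X} recently proved profinite rigidity among lattices in $\mathrm{PSL}(2,\C)$. These works have all finite quotients at their disposal, whereas finite type invariants of pure braids see only nilpotent ones. We do not use their theorems, but like them we recover periodic orbits from Lefschetz numbers. Periodic orbits are also known to determine pseudo-Anosov flows through their free homotopy classes, once the fundamental groups have been identified \cite{B-F-M}. Here no such identification is given.

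The proof goes as follows. The Lefschetz number of a braid is a combination of braids with one more strand, as in Jiang and Zheng \cite{J-Z}. Its Gauss diagram invariants are Gauss diagram invariants of the original braid (sect.~6). A strictly convex norm (sect.~4) lets us control cancellation among its terms. Two pseudo-Anosov braids with the same invariants therefore have matching periodic points (sect.~5). The linking numbers of these points determine the map (sect.~3).

\section{Fixed points and admissible relations}

A pure braid is a loop of labelled points in $\C$. Extend $b\in P_n$ to an isotopy $f_s$ of $\hat\C=\C\cup\{\infty\}$ which fixes $\infty$ and starts at the identity, and put $f=f_1$. Let $P$ be the set of the $n$ points. The points of $P\cup\{\infty\}$ are \emph{marked}. An ordered set $Y$ of unmarked fixed points traces additional strands and gives a braid $b\cup Y$, defined up to conjugacy.

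The kernel of $P_{n+1}\to P_n$ is the free group $F=\pi_1(\C\setminus P)$. For $b\ne1$, the preimage $\pi$ of $\langle b\rangle$ is the fundamental group of the mapping torus of $f$ on $\C\setminus P$. We write $\deg:\pi\to\Z$ for the exponent of $b$.

Blow up the marked points to circles. The generalized Lefschetz number of $f$ on this compact surface is the sum of its fixed point classes, weighted by their indices. Replace each class by the braid which it traces. This gives an integer combination $R(b)$ of conjugacy classes of $P_{n+1}$, depending only on the conjugacy class of $b$. We use the following standard properties \cite{F-H,J-G,J-Z}.
\begin{itemize}
\item[(R1)] $R(b)$ is the alternating sum of the traces on cellular chains with local coefficients. In particular, for a representation $\rho$ of $P_{n+1}$ on $V$,
\[\tr\rho(R(b))=\tr(b\,|\,H^0(F;V))-\tr(b\,|\,H^1(F;V)).\]
\item[(R2)] If $d_j$ deletes the strand $j$, then $R(d_jb)=d_jR(b)+[b]$, where in the last term $j$ is relabelled as the new strand. (Choose $f$ with a sink at $j$.)
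\item[(R3)] If $f$ is pseudo-Anosov, then
\[R(b)=\sum_x\ind(f,x)\,[b\cup x]-\sum_pk_p\,[b\cup p^+].\]
Here $x$ runs over the unmarked fixed points. Their indices are non-zero, and negative when the prongs are fixed. The point $p$ runs over the marked points whose prongs are fixed, $k_p$ is the number of prongs, and $p^+$ is a strand following a prong close to $p$.
\end{itemize}
For pseudo-Anosov maps we refer to \cite{F-L-P}. One-pronged singularities are allowed at marked points.

\begin{defin}
A family $\sim$ of equivalence relations on the sets of conjugacy classes of all the groups $P_n$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] it is preserved by relabelling strands, deleting strands and taking positive powers;
\item[(A2)] equivalent braids with at most three strands are conjugate;
\item[(A3)] $b\sim b'$ implies $R(b)=R(b')$ in the free abelian group on $\sim$-classes.
\end{itemize}
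\end{defin}

In particular, equivalent braids have the same linking numbers.

\begin{theor}\label{core}
For every admissible relation, equivalent pure braids are conjugate in $P_n$.
\end{theor}

The proof occupies sections 3--5. A function on a monoid has \emph{degree at most $k$} if its linear extension vanishes on $I^{k+1}$, where $I$ is the augmentation ideal. We need the following well-known fact.

\begin{lem}\label{free}
Rational class functions of finite degree separate the conjugacy classes of the free group $F_2=\langle\xi,\eta\rangle$.
\end{lem}

\begin{proof}
Send $\xi,\eta$ to matrices $1+\tau A$, $1+\tau B$. The Taylor coefficients of the character are complex combinations of such functions. So two elements which are not separated have the same trace in every complex representation. They are then conjugate in every finite quotient, and free groups are conjugacy separable.
\end{proof}

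\section{Linking numbers determine a pseudo-Anosov map}

Let $f$ be a pseudo-Anosov map of $\hat\C$, with an isotopy $f_s$ as above. Let $X$ be its set of periodic points in $\C$; all sets $\Fix$ are taken in $\C$. For $x\neq y$ let $\theta(x,y)$ be the variation of $\frac1{2\pi}\arg(f_sx-f_sy)$. For distinct $x,y\in\Fix f^N$ put
\[L_N(x,y)=\sum_{0\le t<N}\theta(f^tx,f^ty)\in\Z,\qquad \ell(x,y)=L_N(x,y)/N .\]
We extend these linearly to combinations of points. \emph{In this section $N$ runs through the factorials.} The action of $\Z$ on $X$ extends to the profinite completion $\hat\Z$, and we write it $x\mapsto f^\kappa x$. Primes refer to a second map $f'$.

\begin{theor}\label{rigid}
Let $h:X\to X'$ be a bijection which preserves $\ell$ and maps $\Fix f^N$ onto $\Fix f'^N$ for all factorials $N\geq1$. Assume that $f$ and $f'$ fix all their singular points, and that $\Fix f$ contains three regular points with regular images. Then for some $\kappa\in\hat\Z$ the map $f'^\kappa h$ extends to a homeomorphism $H$ of $\hat\C$ fixing $\infty$, and
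\[f'=Hf^\epsilon H^{-1},\qquad \epsilon=\deg H=\pm1 .\]
\end{theor}

We do not assume that $h$ commutes with the dynamics.

For a path $\alpha$ from $x_0$ to $x_1$ in $\C\setminus\{y\}$, let $\angle(\alpha,y)$ be the variation of $\frac1{2\pi}\arg(\cdot-y)$ along $\alpha$. The homotopy $f_s\alpha$ shows that
\begin{equation}\label{angle}
\theta(x_1,y)-\theta(x_0,y)=\angle(f\alpha,fy)-\angle(\alpha,y).
\end{equation}

Let $p\in\Fix f$ be regular. Its stable and unstable leaves are dense lines which contain no other periodic point. Let $W(p)$ be their union. A \emph{homoclinic point} is a point $z\neq p$ lying on both. Let $\gamma_z$ be the loop going from $p$ to $z$ in the unstable leaf and back in the stable leaf, and put $w_z=\wind(\gamma_z,\cdot)$.

Let $\mathcal A_p$ be the additive group of functions on $X\setminus\{p\}$ generated by $1$ and the $w_z$. It is invariant under $f$. Each of its elements extends to a locally constant function on the complement of finitely many compact arcs of the two leaves.

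A \emph{$p$-polygon} is a closed disc $U$ bounded by arcs lying alternately in the two leaves. Every point of $\hat\C$, singular or not, has arbitrarily small neighbourhoods of this kind. As a chain, $\partial U$ is the alternating sum of the $\gamma_z$ over the corners. Hence
\begin{equation}\label{poly}
1_U=1_U(\infty)+\textstyle\sum\pm w_z\in\mathcal A_p .
\end{equation}

\begin{defin}
A sequence $x_N\in\Fix f^N$ \emph{stays at $p$} if, for each neighbourhood $U$ of $p$, the number of $t\in\Z/N\Z$ with $f^tx_N\notin U$ is bounded.
\end{defin}

\begin{lem}\label{limit}
Suppose that $x_N$ stays at $p$. There are a subsequence, homoclinic points $z_1,\dots,z_r$ and $\kappa_1,\dots,\kappa_r\in\hat\Z$ such that, for each $y\in X\setminus\{p\}$ and all large $N$ in the subsequence,
\[L_N(x_N,y)-L_N(p,y)=\sum_jw_{z_j}(f^{\kappa_j}y).\]
\end{lem}

\begin{proof}
Take a small closed flat square $U_0$ about $p$ on which $f^{\pm1}$ are linear. Along a subsequence, the times at which the orbit of $x_N$ is outside $U_0$ lie within bounded distance of $r$ such times $k_j(N)$, whose mutual distances tend to infinity. We may assume that $f^{k_j}x_N\to z_j$ and $k_j\to\kappa_j$. The orbit of $z_j$ is outside $U_0$ only finitely often, so $z_j$ is homoclinic.

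Fix $y$, and a round disc $B$ about $p$ which misses its orbit. For $x\in B$ and $y'$ in that orbit, put $a(x,y')=\angle([p,x],y')$. For $x$ close to $p$, (\ref{angle}) gives
\[\theta(x,y')-\theta(p,y')=a(fx,fy')-a(x,y').\]
For $T$ large, hyperbolicity of $p$ shows that this applies to $x=f^tx_N$ whenever $t$ has distance at least $T$ from all the $k_j$. The sum defining $L_N(x_N,y)-L_N(p,y)$ telescopes over these times. It equals $\sum_jE(f^{k_j}x_N,f^{k_j}y)$, where
\begin{align*}
E(x,y')={}&a(f^{-T}x,f^{-T}y')-a(f^Tx,f^Ty')\\
&+\sum_{-T\le t<T}\bigl(\theta(f^tx,f^ty')-\theta(p,f^ty')\bigr).
\end{align*}
This function is continuous in $x$ near $z_j$, and $f^{k_j}y=f^{\kappa_j}y$ for large $N$. Apply (\ref{angle}) to the iterates of the unstable half of $\gamma_{z_j}$ for $t<0$, and of its stable half for $t\ge0$. For large $T$ the extreme iterates lie in $B$, and we get $E(z_j,y')=w_{z_j}(y')$. So the left side of the formula converges to the right side. Both are integers.
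\end{proof}

Let $z$ be homoclinic. The closing lemma gives $z_N\in\Fix f^N$ such that the distance from $f^tz_N$ to $f^tz$ tends to $0$, uniformly for $|t|\le N/2$. The preceding proof applies with $r=1$ and $k_1=0$. So for each $y\in X\setminus\{p\}$ and all large $N$,
\begin{equation}\label{approx}
L_N(z_N,y)-L_N(p,y)=w_z(y).
\end{equation}
Since $z_N\to z\notin X$, the points $z_N$ leave every finite subset of $X$.

\begin{lem}\label{span}
Let $Z\subset\Fix f$.
\begin{itemize}
\item[(a)] For each $s\in Z$ there is an $f$-invariant integer combination $D$ of points of $X\setminus Z$, of total weight $0$, with $\ell(D,s)=1$ and $\ell(D,y)=0$ for the other $y\in Z$.
\item[(b)] For $i=1,2$ let $\phi_i=c_i+\sum_{y\in Z}c_{iy}\,\ell(\cdot,y)$, where $(c_{iy})_y\ne0$. Then $\phi_1\phi_2\neq0$ at some point of $X\setminus Z$.
\end{itemize}
\end{lem}

\begin{proof}
Take a regular point $q\in X\setminus Z$ of period $d$, and apply the above to $f^d$ and $q$. Put $M=dN$. By (\ref{poly}), some sum $\sum\pm w_z$ equals $1$ at $s$ and $0$ on the rest of $Z$. By (\ref{approx}), the combination $D=\sum_{0\le t<M}f^t\sum\pm(z_N-q)$ satisfies (a) for large $N$.

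Its points are regular, and $\phi_1(D)=c_{1s}$. So we can start again with a regular $q$ such that $\phi_1(q)\ne0$. There is a homoclinic $z$ with $\sum_yc_{2y}w_z(y)\neq0$. Since $\phi_i(z_N)=\phi_i(q)+M^{-1}\sum_yc_{iy}w_z(y)$, the point $z_N$ satisfies (b) for large $N$.
\end{proof}

The parallelogram in the next proof is Fried's construction of local sections \cite{Fr}.

\begin{lem}\label{bounded}
Suppose that $f$ fixes its singular points. Let $x_N\in\Fix f^N$ leave every finite set, and let $L_N(x_N,y)-L_N(p,y)$ be bounded for each $y\in X\setminus\{p\}$. Then $x_N$ stays at $p$.
\end{lem}

\begin{proof}
Consider chains $\alpha$ of flat segments in $\C$, with $f$-invariant boundary, which meet $X$ in a finite set not containing $p$. A \emph{test function} is a function $\psi=c+\wind(f\alpha-\alpha,\cdot)$ with $c$ constant. These functions are bounded and form a group. If the orbit of $x\in\Fix f^N$ misses $\alpha$, then (\ref{angle}) gives
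\[\sum_{0\le t<N}\psi(f^tx)=cN+L_N(\partial\alpha,x)\]
for $N$ divisible by the periods in $\partial\alpha$. So if $\psi(p)=0$, the sums $\sum_t\psi(f^tx_N)$ are bounded. Given a neighbourhood $U$ of $p$, it suffices to find a test function $\psi\geq0$ with $\psi(p)=0$ and $\psi\ge1$ outside $U$.

Lemma~\ref{span}(a) gives a test function $\psi_0$ equal to $1$ near $p$, and to $0$ near $\infty$ and the singular points. Indeed, $X$ is countable, so $D$ bounds a chain of broken segments meeting $X$ only in $D$.

Let $o\ne p,\infty$ be regular. Take a small flat square centred at $o$ which avoids $p$, $\infty$ and the singular points. Choose periodic points $a=(u_a,s_a)$ and $a'=(u_{a'},s_{a'})$ in opposite open quadrants, where $u$ is the expanded coordinate. Let $f^M$ fix both with their prongs, and let $\Lambda$ be its dilatation. Put
\[r=\Bigl(\frac{\Lambda u_a+u_{a'}}{\Lambda+1},\ \frac{s_a+\Lambda s_{a'}}{\Lambda+1}\Bigr),\qquad r'=a+a'-r .\]
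The derivative of $f^M$ at $a$ and $a'$ is $\mathrm{diag}(\Lambda,\Lambda^{-1})$. Hence $f^M[a,r]=[a,r']$ and $f^M[a',r']=[a',r]$. For $\alpha=\sum_{0\le t<M}f^t([a,r]+[a',r'])$, the cycle $f\alpha-\alpha$ bounds the parallelogram $Q$ with vertices $a,r',a',r$. For large $M$ it contains $o$ in its interior. Bend the two segments slightly, so that they meet $X$ only at their ends. Then $1_Q$ is a test function.

Choose an open neighbourhood $U_1\subset U$ of $p$ on which $\psi_0=1$, and open neighbourhoods of $\infty$ and of the singular points on which $\psi_0=0$. Cover the rest of the sphere by finitely many such $Q_i$. For large $C$, the function $\psi=1-\psi_0+C\sum1_{Q_i}$ is as required.
\end{proof}

\begin{lem}\label{indep}
Let $\kappa_1,\dots,\kappa_r$ be distinct in $\hat\Z/\Z$, and let $O_1,\dots,O_r$ be non-empty open sets. There is $y\in X$ with $f^{\kappa_j}y\in O_j$ for all $j$.
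\end{lem}

\begin{proof}
The mutual distances of the residues $\kappa_j\bmod N$ tend to infinity. Each $O_j$ contains a cylinder of a Markov partition, which we take away from $\infty$. The transition matrix is primitive. So for large $N$ some closed path of length $N$ passes through these cylinders at these times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $p$ be any of the three given fixed points, and $p'=h(p)$.

\emph{Step 1: the image of a polygon.} Let $z$ be homoclinic to $p$. By (\ref{approx}) and Lemma~\ref{bounded}, the sequence $h(z_N)$ stays at $p'$. By Lemma~\ref{limit}, $w_z\circ h^{-1}$ is a finite sum of functions $w_{z'}\circ f'^{\kappa}$. So for a $p$-polygon $U$,
\[1_U\circ h^{-1}=\sum_j\varphi_j\circ f'^{\kappa_j}\quad\text{on }X'\setminus\{p'\},\]
with $\varphi_j\in\mathcal A_{p'}$ and with the $\kappa_j$ distinct modulo $\Z$. Each value of $\varphi_j$ is taken on an open set. If two of the $\varphi_j$ were non-constant, the sum would take at least three values by Lemma~\ref{indep}. Therefore $1_U\circ h^{-1}=\varphi_U\circ f'^{\kappa(U)}$ with $\varphi_U\in\mathcal A_{p'}$.

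If two polygons are disjoint, then Lemma~\ref{indep} forces their exponents to agree modulo $\Z$. This also holds when they belong to different points $p$. Any two small polygons are disjoint from a third. So one exponent $\kappa$ serves for all small polygons. The bijection $H=f'^\kappa h$ satisfies the hypotheses on $h$, and
\begin{equation}\label{image}
1_U\circ H^{-1}\in\mathcal A_{p'}\quad\text{for every small $p$-polygon }U.
\end{equation}

\emph{Step 2: continuity.} Let $y_k\in X'$ converge to $\zeta$. The point $\zeta$ lies in at most two of the three sets $W(p')$. Use the third. By (\ref{image}), $1_U(H^{-1}y_k)$ is eventually constant for every small $p$-polygon $U$, so $H^{-1}y_k$ converges. Thus $H^{-1}$ extends continuously to $\hat\C$.

Now apply the same argument to the bijection $H^{-1}$. It shows that $Hf^{-\kappa'}$ extends continuously for some $\kappa'$. Then $f^{-\kappa'}$ is continuous on $X$, and $\kappa'\in\Z$ by Lemma~\ref{indep}. So $H$ extends to a homeomorphism, and (\ref{image}) also holds with $f$ and $f'$ exchanged.

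\emph{Step 3: the foliations.} By (\ref{image}), $H$ maps each side of a small $p$-polygon into a finite union of leaf arcs of $W(p')$, and likewise for $H^{-1}$. So $H$ matches the germs of half-arcs of $W(p)$ at a point with those of $W(p')$ at its image. There are two or four of them. A homeomorphism preserves or reverses their cyclic order, so opposite half-arcs go to opposite half-arcs. Hence $H$ maps the two leaves of $p$ onto the two leaves of $p'$, in some order. These leaves are dense, so $H$ maps the pair of invariant foliations of $f$ to that of $f'$. By unique ergodicity it scales the transverse measures.

The dilatations of $f$ and $f'$ agree, both being $\lim|\Fix f^N|^{1/N}$. Consequently $H^{-1}f'Hf^{-\epsilon}$ is an orientation preserving isometry of the flat metric for some $\epsilon=\pm1$. It is thus a conformal automorphism of a sphere with three fixed points, so it is the identity. Now $H$ maps periodic points onto periodic points and $X$ onto $X'$, hence it fixes $\infty$.

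Finally, the isotopies $Hf_s^\epsilon H^{-1}$ and $f'_s$ differ by a number of full rotations. This gives $\ell=\epsilon\deg(H)\,\ell+\text{const}$. By Lemma~\ref{span}, $\ell$ is not constant. So $\epsilon=\deg H$.
\end{proof}

\section{Construction of a strictly convex norm}

In this section and the next, $\sim$ is an admissible relation.

\begin{defin}
A \emph{unitary family} of $P_m$ is a family $\rho=\rho_\tau$ of finite-dimensional complex representations, real analytic in $\tau$ near $0$ and trivial at $\tau=0$, with the following properties. For each small $\tau>0$ it preserves a positive definite Hermitian form, and its character is constant on $\sim$-classes.
\end{defin}

The characters $\exp(i\tau\sum c_{jk}\lk(j,k))$ with real $c_{jk}$ are examples. Unitary families are closed under sums, tensor products and pull-back by deletion of a strand.

Write $P_{m+1}=F\rtimes P_m$ with $F=\langle x_1,\dots,x_m\rangle$. An element $b\in P_m$ commutes with $x_1\cdots x_m$, and $b^{-1}x_jb=w_jx_jw_j^{-1}$ with $w_j\in F$. A unitary family $\rho$ of $P_{m+1}$ on $V$ is \emph{positive} if all eigenvalues of all $X_j=\rho(x_j)$ have the form $e^{i\vartheta}$ with $c\tau\le\vartheta\le C\tau$, for some $c,C>0$ and all small $\tau>0$. Every family becomes positive after multiplication by $\exp(iC'\tau\sum_j\lk(j,m+1))$ with $C'$ large.

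For $a\in V^m$, let $F$ act affinely on $V$ by $x_j\cdot_au=a_j+X_j(u-a_j)$. Put
\[b\cdot a=\bigl(\rho(b)(w_j\cdot_aa_j)\bigr)_{j=1,\dots,m}.\]
This is a linear action of $P_m$ which preserves the diagonal $V\subset V^m$. Let $\rho^+$ be the action on $V^m/V$. It is a form of the Long--Moody construction \cite{Lo}, which is known to preserve Hermitian structures. We need definiteness.

\begin{lem}\label{LM}
If $\rho$ is positive, then $\rho^+$ is a unitary family of $P_m$.
\end{lem}

\begin{proof}
The family $\rho^+$ is analytic and trivial at $0$. Let $\tau>0$ be small. The operators $1-X_j$ are invertible, so $H^0(F;V)=0$. The cocycles $x_j\mapsto(1-X_j)a_j$ identify $\rho^+$ with $H^1(F;V)$. By (R1), $\tr\rho^+(b)=-\tr\rho(R(b))$. By (A3) this is constant on $\sim$-classes.

Let $\omega$ be the imaginary part of an invariant positive form on $V$. Let $\mathcal H=V\times\R$ be the Heisenberg group, with
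\[(u,s)(u',s')=(u+u',\,s+s'+\omega(u,u')).\]
Define $A_a:F\to\mathcal H\rtimes U(V)$ by $A_a(x_j)=(a_j,0)X_j(a_j,0)^{-1}$. Checking on generators gives
\[A_{b\cdot a}(x)=\rho(b)A_a(b^{-1}xb)\rho(b)^{-1}.\]
Therefore the $\R$-coordinate of $A_a(x_1\cdots x_m)$ is invariant under $P_m$. It is the Hermitian form
\[-\sum_j\omega(a_j,X_ja_j)+\sum_{j<k}\omega(u_j,u_k),\qquad u_j=X_1\cdots X_{j-1}(1-X_j)a_j .\]
The first sum is definite, of size at least $\sin(c\tau)\sum|a_j|^2$. The second is $O(\tau^2)\sum|a_j|^2$. So $V^m$ is unitary, and so is its quotient.
\end{proof}

\begin{lem}\label{faithful}
Every $g\neq1$ in $F$ acts non-trivially in some unitary family of $P_{m+1}$.
\end{lem}

\begin{proof}
Let $\mathcal N\subset F$ be the common kernel. Take $g\in\mathcal N$ and a positive family $\rho$ of $P_{m+1}$. Pull $\rho$ back to $P_{m+2}$ by deleting the strand $m+1$, and multiply it by $\exp(ic\tau\lk(m+1,m+2))$. Call the result $\sigma_c$. It is positive for $c>0$, so $\sigma_c^+(g)=1$ by Lemma~\ref{LM}. This identity is analytic in $(c,\tau)$, so it holds for $c=0$.

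At $c=0$ the affine action of $x_{m+1}$ is trivial, and $\sigma_0(g)=1$. So the words $w_j$ of $g$ matter only after deleting the strand $m+1$. This deletion kills $g\in P_{m+1}\subset P_{m+2}$. Hence for $j\le m$ the word $w_j$ becomes a power of $x_j$, and $g$ fixes $a_j$. The braid obtained from $g$ by doubling the strand $m+1$ commutes with $x_{m+1}$. It has the form $gg^*$, where $g^*\in\langle x_1,\dots,x_{m+1}\rangle$ becomes $g$ under the deletion. So we may take $w_{m+1}=g^*$, and $g$ sends $a_{m+1}$ to $g\cdot_aa_{m+1}$.

It follows that $g\cdot_a0=0$ for all $a$. In terms of Fox derivatives,
\[\sum_j\rho(\partial g/\partial x_j)(1-X_j)a_j=0.\]
Thus $\rho(\partial g/\partial x_j)=0$ for every positive $\rho$. Finitely many distinct elements of $F/\mathcal N$ have distinct images in some positive family, and are therefore linearly independent in a sum of its tensor powers. So all $\partial g/\partial x_j$ vanish in $\Z[F/\mathcal N]$. By Magnus's theorem \cite[ch.~3]{Bi}, this means that $g\in[\mathcal N,\mathcal N]$. The free group $\mathcal N$ is perfect, hence trivial.
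\end{proof}

\begin{propo}\label{norm}
There is a function $\|\cdot\|$ from $P_{n+1}$ to a totally ordered real vector space, constant on $\sim$-classes, with
\[\|g^k\|=k\|g\|\quad(k\ge1),\qquad\|g_1g_2\|\le\|g_1\|+\|g_2\|.\]
Moreover, if $g_1,g_2\in\pi$ have degrees $n_1,n_2>0$ and
\[\frac{\|g_1\|}{n_1}=\frac{\|g_2\|}{n_2}=\frac{\|g_1g_2\|}{n_1+n_2},\]
then $(g_1g_2)^{n_1}=g_1^{n_1+n_2}$.
\end{propo}

\begin{proof}
For a unitary family put $\|g\|_\rho=\bigl(-\tr(\log\rho_\tau(g))^2\bigr)^{1/2}$. This is a convergent series in $\tau^{1/2}$. We order such series by their values for small $\tau>0$. It is determined by the traces of the powers of $g$, hence by the $\sim$-class. For small $\tau$ it is the distance from $1$ to $\rho_\tau(g)$ in the bi-invariant Riemannian metric of the unitary group. This gives homogeneity and the triangle inequality.

By Lemma~\ref{faithful}, some sequence of unitary families has no common kernel in $F$. Let $\|g\|$ be the sequence of their norms, ordered lexicographically. A minimizing broken geodesic has no corner. So under the last hypothesis, $\log\rho(g_1)/n_1=\log\rho(g_2)/n_2$ in each family of the sequence. Each of them then kills $(g_1g_2)^{n_1}g_1^{-n_1-n_2}$, which lies in $F$.
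\end{proof}

\section{Equivalent pure braids are conjugate}

Let $b$ be pseudo-Anosov. Choose a Markov partition for $f$. Its transition graph is strongly connected. A closed path $w$ of length $k$ determines a point $x_w\in\hat\C$ fixed by $f^k$, and every periodic point arises in this way.

Consider the universal cover of $\C\setminus P$, completed for the flat metric, and choose a lift of each rectangle. Let $g_w\in\pi$ be the lift of $f^k$ determined by $w$ which maps the lifted initial rectangle across itself. It fixes the corresponding lift of $x_w$. Its conjugacy class is $b^k\cup x_w$, or $b^k\cup x_w^+$ if $x_w$ is marked. Concatenation at a vertex corresponds to multiplication. A lift of $f^k$ has at most one fixed point, since it would rescale the transverse measures of the geodesic joining two of them. So if $w,w'$ start at the same vertex and $g_w,g_{w'}$ have a common positive power, then $x_w=x_{w'}$.

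\begin{lem}\label{extreme}
Let $\phi=c_0\deg+\sum_{p\in P}c_p\lk(\cdot,p):\pi\to\R$ with $(c_p)\neq0$. For some $N$, a class with $\phi\neq0$ has non-zero coefficient in $R(b^N)$ modulo $\sim$.
\end{lem}

\begin{proof}
By Lemma~\ref{span}(b) we may assume, changing the sign if necessary, that $\phi(g_w)>0$ for some $w$. Put $\nu(w)=(\phi(g_w),\|g_w\|)/\deg g_w$, ordered lexicographically. It depends only on the orbit of $x_w$.

A closed path which is not a simple cycle is, after a cyclic shift, a concatenation $w_1w_2$. Then $\nu(w)$ is at most a weighted mean of $\nu(w_1)$ and $\nu(w_2)$. So $\nu$ has a maximum $\nu_0$, attained on a simple cycle. If $\nu(w_1w_2)=\nu_0$, then $\nu(w_1)=\nu(w_2)=\nu_0$, and Proposition~\ref{norm} gives $x_{w_1w_2}=x_{w_1}$. By induction on the length, every maximizing orbit comes from a simple cycle. So there are finitely many of them.

Let $f^N$ fix all their points and prongs. By (R3), $R(b^N)$ has terms with $\nu=\nu_0$, and all of these have negative coefficient. Equivalent terms have the same $\nu$, so these terms cannot cancel.
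\end{proof}

Call a pure braid \emph{degenerate} if its mapping class preserves an arc joining two distinct marked points.

\begin{lem}\label{match}
Let $b$ be pseudo-Anosov and $b\sim b'$. Then $b'$ is pseudo-Anosov. The sets $Y,Y'$ of all unmarked fixed points can be ordered so that $b\cup Y\sim b'\cup Y'$.
\end{lem}

\begin{proof}
A degenerate braid $c$ has a representative which is the identity near the arc. Each of its fixed point classes contains a point off the arc. So all terms of $R(c^N)$ are degenerate. By (\ref{angle}), they all satisfy $\lk(\cdot,p)=\lk(\cdot,q)$ if the arc joins finite points $p,q$. They all satisfy $\lk(\cdot,p)=c_0N$, for some constant $c_0$, if it joins $p$ to $\infty$. Lemma~\ref{extreme} now shows that \emph{no degenerate braid is equivalent to a pseudo-Anosov braid.}

Let $m=|Y|$, and apply $R$ linearly $m$ times. The boundary terms in (R3) are degenerate, and adding fixed points to $b$ keeps it pseudo-Anosov. Hence
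\[R^m(b)=\prod_{x\in Y}\ind(f,x)\sum_{\text{orderings of }Y}[b\cup Y]\ +\ \text{degenerate terms}.\]
All the pseudo-Anosov terms have the same sign, so they survive modulo $\sim$. By (A3), $b\cup Y$ is equivalent to a non-degenerate term of $R^m(b')$.

Suppose that $b'$ is not pseudo-Anosov. Being pure, it preserves a curve with two points $p,q\in P$ inside and a point $r\in P$ outside. Choosing representatives which preserve this curve, we see that it persists in every term of $R^m(b')$. So each new strand $x$ satisfies $\lk(x,p)=\lk(x,q)$ or $\lk(x,r)=\lk(p,r)$. The same applies to all powers of $b$ and $b'$. Thus
\[\bigl(\ell(x,p)-\ell(x,q)\bigr)\bigl(\ell(x,r)-\ell(p,r)\bigr)=0\quad\text{for all }x\in X\setminus P,\]
contrary to Lemma~\ref{span}(b).

So $b'$ is pseudo-Anosov, and the non-degenerate terms of $R^m(b')$ come from $m$ distinct points of $Y'$. By symmetry $|Y'|=m$.
\end{proof}

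\begin{proof}[Proof of Theorem~\ref{core}]
\emph{Step 1: $b$ is pseudo-Anosov.} Roots are unique in $P_n$ (Bardakov, Kim--Rolfsen; see \cite{L-L}), so we may pass to powers. We may thus assume that $f$ and $f'$ fix their singular points, and that $|\Fix f|$ exceeds their total number by at least three.

Lemma~\ref{match} matches $\Fix f$ with $\Fix f'$. Once $\Fix f^{k!}$ has been matched, raise the two braids on these sets to the power $k+1$ and apply the lemma again. This builds a bijection $h:X\to X'$, respecting the labels of $P$, under which the braids traced by finite sets are equivalent. By Theorem~\ref{rigid}, $f'=Hf^\epsilon H^{-1}$ with $H=f'^\kappa h$ on $X$. The map $f'^\kappa$ only shifts time in these braids, so $H$ also preserves their $\sim$-classes.

If $\epsilon=1$, then $b$ and $b'$ are conjugate modulo the centre. Their linking numbers agree, so they are conjugate.

Suppose that $\epsilon=-1$. Fix $p,q\in P$. Keeping only $p,q$ and the new strand gives a homomorphism
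\[\chi:\pi\to P_3/\text{centre}=\pi_1(\C\setminus\{0,1\})=\langle\xi,\eta\rangle.\]
Reversing both time and the orientation of the plane replaces a word $u$ in $\xi,\eta$ by the word $\bar u$ read backwards. So by (A1), (A2) and uniqueness of roots in $F_2$, the element $u=\chi(g_w)$ is conjugate to $\bar u$ whenever $x_w\notin\{p,q,\infty\}$. In the remaining cases $u$ is conjugate to a power of $\xi$, $\eta$ or $\xi\eta$, and the same holds.

The elements $\chi(g_w)$, for $w$ starting at a fixed vertex, form a semigroup. By Lemma~\ref{span}(b) and strong connectivity, it spans $H_1(F_2;\mathbb Q)$. In a unipotent quotient of the Malcev completion of $F_2$, its Zariski closure is a subgroup mapping onto the abelianization, hence the whole group. Functions of finite degree are polynomials on such quotients. So every class function $\varphi$ of finite degree satisfies $\varphi(u)=\varphi(\bar u)$ on all of $F_2$. But $\xi^2\eta\xi\eta^2$ is not conjugate to its reverse. This contradicts Lemma~\ref{free}.

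\emph{Step 2: the general case.} We use induction on $n$, starting from (A2). Let $n\ge4$. By (A1), corresponding proper sub-braids of $b$ and $b'$ are conjugate. By Step~1 we may assume that neither braid is pseudo-Anosov.

A \emph{block} of a pure braid is a set $J$ with $2\le|J|<n$ enclosed by an invariant curve. Such a braid is a cable. Up to conjugacy it is determined by its inner braid on $J$ and its outer braid on $(P\setminus J)\cup\{j\}$, for any $j\in J$. So it suffices to find a common block. Invariant curves pass to sub-braids, and they pass from the inner or outer braid to the cable. Let $I$ be a block of $b$ and $J$ a block of $b'$.
\begin{enumerate}
\item If $I\cap J=\emptyset$, then $I$ is a block of the outer braid of $b'$, hence of $b'$.
\item If $|I\cap J|\ge2$, the two inner braids show that $I\cap J$ is a common block.
\item If $I\cap J=\{j\}$ and $I\cup J\neq P$, the two outer braids show that $I\cup J$ is a common block.
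\item If $I\cap J=\{j\}$ and $I\cup J=P$, we may assume that $|I|\ge3$. Represent $J$ by a point other than $j$. Then $I\setminus\{j\}$ is a block of the outer braid of $b'$, hence of $b'$, and case~2 applies.\qedhere
\end{enumerate}
\end{proof}

\section{$T$-invariants separate global knots in $T^2\times\R$}

A global knot in $T^2\times\R$ is a closed braid in the annulus $A=S^1\times\R$, whose second coordinate is the height. Identify $A$ with $\C\setminus\{0\}$ so that the top end is at $0$. The pure braid group of $A$ on $n$ strands becomes $P_{n+1}$, with a constant strand labelled $0$. The \emph{winding number} of the strand $i$ is $\lk(0,i)$.

In a diagram on the torus write $e_{ij}$, respectively $\bar e_{ij}$, for a crossing at which $i$ passes over $j$ to the right, respectively to the left. These two crossings have opposite writhes. Let $M_n$ be the monoid on these letters in which letters with disjoint indices commute. A diagram gives a word in $M_n$.

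Expanding $w=\prod(1+(e-1))$ shows that a function on $M_n$ has degree at most $k$ if and only if it is a weighted count of the scattered subwords of length at most $k$. In particular, functions of finite degree form an algebra.

\begin{defin}
Let $\mathcal V_n$ be the algebra of functions $\varphi:M_n\to\mathbb Q$ of finite degree, with $\varphi(uw)=\varphi(wu)$, whose value on the word of a pure annular braid depends only on its conjugacy class. Write $b\equiv b'$ if $b$ and $b'$ have the same winding numbers and all $\varphi\in\mathcal V_n$ agree on them.
\end{defin}

\begin{lem}\label{three}
If $b\equiv b'$, then $b^N\equiv b'^N$ for $N\ge1$. Corresponding sub-braids on at most three of the strands $0,\dots,n$ are conjugate.
\end{lem}

\begin{proof}
If $\varphi\in\mathcal V_n$, then $w\mapsto\varphi(w^N)$ lies in $\mathcal V_n$. This is the first claim.

Modulo the centre, the sub-braid on $0,i,j$ is the loop $z_j/z_i$ in $\C\setminus\{0,1\}$. It meets the cuts $(0,1)$ and $(1,\infty)$ exactly at the crossings of $i$ and $j$. So it is the image of the word in the free group on $e_{ij},e_{ji}$, where $\bar e=e^{-1}$ and the other letters are erased. Class functions of finite degree on this group pull back to $\mathcal V_n$. By Lemma~\ref{free} and the winding numbers, the sub-braid is determined. In particular so is $\lk(i,j)$.

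For three strands other than $0$, say $1,2,3$, we use a homomorphism familiar from welded braids. Define $\Theta:M_n\to\langle\xi,\eta\rangle$ by
\[e_{12}\mapsto\xi,\qquad e_{13}\mapsto\xi^{-1},\qquad e_{32}\mapsto\eta,\qquad e_{31}\mapsto\eta^{-1}.\]
All other $e_{ij}$ go to $1$, and barred letters go to the inverses. Then $\Theta(e_{ij}e_{ik})=1$ whenever $\{i,j,k\}=\{1,2,3\}$. So $\Theta$ respects the braid relation $e_{ij}e_{ik}e_{jk}=e_{jk}e_{ik}e_{ij}$. On planar diagrams it sends $\sigma_1^2,\sigma_2^2$ to $\xi,\eta$, so it is the quotient map of $P_3$ by its centre.

To make an annular diagram planar after deleting the strand $0$, cut $A$ along a vertical line. Whenever a strand crosses the cut, carry it instead over all the others. This inserts factors $e_{ij}e_{ik}$ or $\bar e_{ij}\bar e_{ik}$, which $\Theta$ kills. So $\Theta$ computes the sub-braid modulo the centre, and we conclude as before.
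\end{proof}

\begin{lem}\label{local}
If $b\equiv b'$, then $R(b)=R(b')$ modulo $\equiv$.
\end{lem}

\begin{proof}
The blown-up surface retracts onto the union of the top circle, the circles about the $n$ points, and the vertical segments $r_j$ from these points to the top. Each circle contributes zero to $R(b)$. By (R1), $-R(b)$ is the trace on the relative chains $r_1,\dots,r_n$. Give $r_j$ a base point $z$ just above $j$ and just to its right. The matrix coefficients record the motion of $z$, which is the new strand.

Between crossings the cells move with their points. When $i$ passes over $j$ to the right, the same holds for all cells but $r_j$. This one is pushed aside by $i$. It becomes the new $r_j$ together with a path going down $r_i$, around $i$, and up again. So the crossing has the matrix $\Lambda(e_{ij})$ with the following entries. The opposite crossing has the inverse matrix, given in the second line.
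\[
\begin{array}{c|cccc}
&(i,i)&(j,j)&(j,i)&(k,k),\ k\ne i,j\\ \hline
\Lambda(e_{ij})&e_{zj}e_{ij}&e_{ij}e_{iz}&e_{ij}(1-e_{iz}e_{zi})&e_{ij}\\
\Lambda(\bar e_{ij})&\bar e_{ij}\bar e_{zj}&\bar e_{iz}\bar e_{ij}&(e_{zi}-\bar e_{iz})\bar e_{ij}\bar e_{zj}&\bar e_{ij}
\end{array}
\]
All other entries vanish. Matrices of letters with disjoint indices commute. We get a homomorphism $\Lambda:M_n\to\mathrm{Mat}_n(\Z M_{n+1})$, congruent to the identity modulo the augmentation ideal. If $w$ is a word of $b$, then $-\tr\Lambda(w)$ is a combination of words of actual diagrams, and it represents $R(b)$.

Let $\varphi\in\mathcal V_{n+1}$. The function $\varphi\circ\tr\Lambda$ has finite degree, is cyclically invariant, and equals $-\varphi(R(b))$ on a word of $b$. So it lies in $\mathcal V_n$, and $\varphi(R(b))=\varphi(R(b'))$.

The difference of the winding numbers of $z$ and of the strand $1$ is the intersection number of their projections, which lies in $\mathcal V_{n+1}$. So the algebra $\mathcal V_{n+1}$ separates the finitely many $\equiv$-classes occurring in $R(b)$ and $R(b')$. It therefore contains a function equal to $1$ on any one of them and to $0$ on the others. Hence the coefficients agree.
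\end{proof}

\begin{propo}\label{annulus}
If $b\equiv b'$, then $b$ and $b'$ are conjugate pure braids of $A$.
\end{propo}

\begin{proof}
Let $\sim$ be the equivalence relation generated by the pairs $(\delta c,\delta c')$, where $c\equiv c'$ and $\delta$ is a composition of deletions and relabellings. The strand $0$ may be deleted too. Lemma~\ref{three} gives (A1) and (A2). Lemma~\ref{local} and (R2) give (A3). Now apply Theorem~\ref{core}.
\end{proof}

Let the global knot $K$ be the closure of the annular $n$-braid $\beta$. The closure of $\beta^n$ is the preimage of $K$ in the $n$-fold cover in the time direction. Label its strands by $\Z/n\Z$, so that the deck transformation adds $1$. Its word $w(K)\in M_n$ is then defined up to cyclic permutation. The next lemma uses the inclusion--exclusion of \cite{G-P-V}.

\begin{lem}\label{gauss}
Let $\varphi\in\mathcal V_n$ with $\varphi(1)=0$. A non-zero multiple of $K\mapsto\varphi(w(K))$ is a $T$-invariant $T_K(\emptyset;c(\emptyset))$ for $G=\Z/n\Z$.
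\end{lem}

\begin{proof}
For a set $C$ of crossings of $K$, let $w_C$ be the subword formed by all their lifts. We claim that $\varphi(w_C)$ depends only on the subdiagram $C$ with its writhes and markings.

Parametrize $K$ by time, that is, by $\R/n\Z$. The marking of a chord is the length of an arc between its ends, and $w_C$ is determined by the positions of the ends. The possible positions, with given cyclic order and markings, form a convex set up to rotation. When we move in this set, two lifted crossings which share a strand are never simultaneous. So $w_C$ changes only by cyclic permutations and by commuting disjoint letters. This proves the claim.

Put $\Phi(C)=\sum_{C'\subset C}(-1)^{|C\setminus C'|}\varphi(w_{C'})$. Then $\varphi(w(K))=\sum_C\Phi(C)$, and $\Phi(C)=0$ when $|C|$ exceeds the degree of $\varphi$. There are finitely many configurations of bounded size with markings in $\{1,\dots,n-1\}$. The sum is invariant under isotopy of closed braids. Clear denominators and apply (T2).
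\end{proof}

\begin{proof}[Proof of Theorem~\ref{torus}]
Isotopic global knots are isotopic through global knots \cite[Lemma~2.1]{F}, so they have the same invariants. Conversely, let the closures of $\beta$ and $\beta'$ have the same homology class and the same invariants. The homology class gives $n$ and the winding numbers of $\beta^n$. By Lemma~\ref{gauss}, $\beta^n\equiv\beta'^n$, so these powers are conjugate by Proposition~\ref{annulus}. The braid group of $A$ is the Artin group of type $\mathbf B_n$. In this group two elements with equal $n$-th powers are conjugate \cite[Theorem~1.1]{L-L}. So $\beta$ and $\beta'$ are conjugate, and the knots are isotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{braids}]
View ordinary braids as braids in a strip of $A$. For $\varphi\in\mathcal V_n$, sum $\varphi(\beta^{n!})$ over all labellings of the strands. This is a class function on $B_n$ with bounded denominators. It is a sum of terms each depending on the signs of boundedly many crossings of $\beta$, so it is a Vassiliev invariant.

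Suppose that all these functions agree on $\beta$ and $\beta'$. Since $\mathcal V_n$ is an algebra, $\beta^{n!}\equiv\beta'^{\,n!}$ for suitable labellings. Apply Proposition~\ref{annulus} and delete the strand $0$: the two powers are conjugate in $B_n$. Roots in $B_n$ are unique up to conjugacy \cite{GM}, so $\beta$ and $\beta'$ are conjugate.

In the same way, non-conjugate $b,b'\in P_n$ are separated by an integer-valued class function $\varphi$ on $P_n$ of some degree $k$. Choose $r$ with $\varphi(b)\not\equiv\varphi(b')\bmod p^r$. The image of $P_n$ in $(\Z/p^r\Z)[P_n]/I^{k+1}$ is a finite $p$-group, and $\varphi\bmod p^r$ is a class function on it.
\end{proof}

\section{$T$-invariants do not separate global knots in higher genus}

We prove Theorem~\ref{genus} for a surface of genus $g\geq2$. The idea is to hide the extra handles in a bigon, where homology does not see them.

\emph{The knots.} Take $T^2=\R^2/\Z^2$ with coordinates $(t,s)$ and the field $\partial_s$. Consider the simple closed curve $s=t/2$, and a rectangle which meets it in two adjacent strands. Put a small disc $\Delta$ between these strands, and insert four positive half twists in the rectangle. For $K_1$, one of them precedes $\Delta$ and three follow it. For $K_2$, three precede $\Delta$ and one follows it.

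\emph{The surface.} Cut $2g-2$ disjoint slits of equal length in $\Delta$, parallel to the $t$-axis, and glue them crosswise in pairs. This gives a surface $F^2$ of genus $g$. The closed form $dt$ has non-degenerate saddles at the ends of the slits. Let $v$ be its dual with respect to a smooth area form which is standard outside $\Delta$. This field preserves area, so it has no limit cycles. Both knots are global for $v$.

\emph{The $T$-invariants agree.} The two projections are regularly homotopic in $T^2\setminus\Delta$. The two diagrams are isotopic in $T^2$, and $H_1(T^2\setminus\Delta)=H_1(T^2)$ is a direct summand of $H_1(F^2)$. So the Gauss diagrams coincide, with their writhes and their markings in $H_1(F^2)$. By (T1), all $T$-invariants agree. Each $K_q^+$ has degree $1$ in $t$ and each knot has degree $2$. Hence the knots are pure for a quotient $G\cong\Z/2\Z$.

\emph{The knots are different.} For a crossing $q$, let $c(q)$ be the conjugacy class of $K_q^+(K_q^-)^{-1}$ in $\pi_1(F^2)$, up to inversion. Form $\sum w(q)\,c(q)$ over the crossings for which neither loop is contractible. This is an isotopy invariant (compare \cite{G-V}): a first Reidemeister move adds an omitted crossing, a second adds two terms which cancel, and a third changes no term.

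The group $\pi_1(T^2\setminus\Delta)$ is free on a loop $x$ in the $t$-direction passing above $\Delta$ and a loop $y$ in the $s$-direction. The loop passing below $\Delta$ is $y^{-1}xy$. A crossing before $\Delta$ splits the knot into $x$ and $y^{-1}xy^2$. A crossing after $\Delta$ splits it into $y^{-1}xy$ and $yx$. The corresponding classes are
\[u=x^{-1}y^{-1}xy^2,\qquad u'=x^{-1}y^2xy^{-1}.\]
These words are cyclically reduced, and $u'$ is not a cyclic permutation of $u^{\pm1}$. Since $g\ge2$, the group $\pi_1(F^2)$ retracts onto $\langle x,y\rangle$, so the classes remain distinct there. The invariant equals $[u]+3[u']$ for $K_1$ and $3[u]+[u']$ for $K_2$. So the knots are not isotopic.

Finally, $u$ and $K_i$ have the independent homology classes $(0,1)$ and $(2,1)$. This is impossible for a knot lying over an annulus. \qed

\medskip
\noindent\textbf{Remarks.}
\begin{enumerate}
\item Our formulas are invariants of knots transversal to the fixed field. We do not claim that they extend to all knots in $T^2\times\R$.
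\item The example is detected by markings in $\pi_1(F^2)$. We do not know whether Gauss diagram formulas with such markings separate global knots on every surface.
\end{enumerate}

\begin{thebibliography}{B-F-M}
\bibitem[BN]{BN} D.~Bar-Natan: \emph{Vassiliev and quantum invariants of braids}, Proc. Sympos. Appl. Math. 51 (1996).
\bibitem[B-F-M]{B-F-M} T.~Barthelm\'e, S.~Frankel, K.~Mann: \emph{Orbit equivalences of pseudo-Anosov flows}, arXiv:2211.10505.
\bibitem[Bi]{Bi} J.~Birman: \emph{Braids, links and mapping class groups}, Ann. of Math. Studies 82 (1974).
\bibitem[F-H]{F-H} E.~Fadell, S.~Husseini: \emph{The Nielsen number on surfaces}, Contemp. Math. 21 (1983).
\bibitem[F-L-P]{F-L-P} A.~Fathi, F.~Laudenbach, V.~Po\'enaru: \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem[F]{F} T.~Fiedler: \emph{Global knot theory in $F^2\times\R$}, arXiv:math/0012087.
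\bibitem[F2]{F2} T.~Fiedler: \emph{Isotopy invariants for closed braids and almost closed braids via loops in stratified spaces}, arXiv:math/0606443.
\bibitem[Fr]{Fr} D.~Fried: \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).
\bibitem[GM]{GM} J.~Gonz\'alez-Meneses: \emph{The $n$th root of a braid is unique up to conjugacy}, Algebr. Geom. Topol. 3 (2003).
\bibitem[GM-P]{GM-P} J.~Gonz\'alez-Meneses, L.~Paris: \emph{Vassiliev invariants for braids on surfaces}, arXiv:math/0006014.
\bibitem[G-P-V]{G-P-V} M.~Goussarov, M.~Polyak, O.~Viro: \emph{Finite type invariants of classical and virtual knots}, Topology 39 (2000).
\bibitem[G-V]{G-V} S.~Grishanov, V.~Vassiliev: \emph{Fiedler type combinatorial formulas for generalized Fiedler type invariants of knots in $M^2\times\R^1$}, Topology Appl. 156 (2009).
\bibitem[J-G]{J-G} B.~Jiang, J.~Guo: \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993).
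\bibitem[J-Z]{J-Z} B.~Jiang, H.~Zheng: \emph{A trace formula for the forcing relation of braids}, arXiv:math/0509117.
\bibitem[L-L]{L-L} E.-K.~Lee, S.-J.~Lee: \emph{Uniqueness of roots up to conjugacy for some affine and finite type Artin groups}, arXiv:0711.0091.
\bibitem[Li]{Li} Y.~Liu: \emph{Mapping classes are almost determined by their finite quotient actions}, arXiv:1906.03602.
\bibitem[Lo]{Lo} D.~Long: \emph{Constructing representations of braid groups}, Comm. Anal. Geom. 2 (1994).
\bibitem[M]{M} V.~Manturov: \emph{Parity in knot theory}, Sb. Math. 201 (2010).
\bibitem[X]{X} X.~Xu: \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\C)$}, arXiv:2608.07350.
\end{thebibliography}
\end{document}
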